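\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{lem}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Ell}{\mathit{Ell}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\bpf}{\noindent{\it Proof.~~}}
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{\Large\bf COMPLEX BORDISM MODULO PROJECTIVE BUNDLES AND ELLIPTIC HOMOLOGY OF LEVEL $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq3$, complex bordism modulo $\IC\IP^{n-1}$-bundles is shown to become, after inverting $n$ and a discriminant, the sum of the elliptic homology theories of the levels $N>1$ dividing~$n$. With nothing inverted, the radical of the ideal of such bundles is the common kernel of the corresponding elliptic genera.
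\end{abstract}

\section*{Introduction}

This paper gives a description of elliptic homology of level $N$ in terms of manifolds and fibre bundles. Fix $n\geq3$. For a space $Z$, let $T_*(Z)\subseteq MU_*(Z)$ consist of the classes of projectivised vector bundles of rank~$n$. We exhibit a class $\Delta\in MU_{24}$, independent of~$n$, and prove that
\[
\big(MU_*(Z)/T_*(Z)\big)\big[\tfrac1n,\Delta^{-1}\big]\;\cong\;\bigoplus_{N\mid n,\;N>1}(\Ell_N)_*(Z)\big[\tfrac1n\big],
\]
where $\Ell_N$ denotes periodic elliptic homology for~$\Gamma_1(N)$. If $n$ is a prime power, only $\Delta$ has to be inverted on the left. We also prove that a stably complex manifold has a power bordant to such a bundle if and only if its elliptic genera of all levels $N>1$ dividing $n$ vanish.

The models for these statements belong to level two. Ochanine \cite{o87} identified the kernel of his genus on rational oriented bordism with the ideal of projectivised complex bundles of even rank. Kreck and Stolz \cite{ks93} built elliptic homology out of spin bordism and $\mathbb{HP}^2$-bundles (see also~\cite{h95}). For general $N$, the genus is due to Hirzebruch \cite{h88}, and the homology theory comes from Landweber's exact functor theorem~\cite{f92}. H\"ohn \cite{h91} and Totaro \cite{t00} described the rational kernel of the Krichever--H\"ohn genus \cite{k90} using twisted projective bundles and flops. For ordinary projective bundles with a fixed fibre, the complex points of the quotient ring are solutions of Hirzebruch's functional equation. These were classified for $n=3$ by Buchstaber and Netay \cite{bn15}, for $n\leq6$ by Bunkova \cite{b18}, and within the class of Krichever genera by Netay~\cite{n16}. Our statements are integral, so we have to solve the equation for all $n$ in every characteristic, and then over rings that may contain nilpotents.

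Section~1 translates the problem into formal group laws and collects the facts we need about elliptic genera. In Section~2 we attach to a formal group law the module of Laurent series spanned by the translates of~$1/x$. The functional equation forces the stabiliser of this module to be the coordinate ring of a curve. Recovering a curve as such a stabiliser is a device from the theory of commuting differential operators \cite{sw85,m90}. Over a field it yields all solutions, and hence the radical of the ideal. In Section~3 we carry out the construction over local rings and obtain the isomorphism displayed above.

Rings are commutative and unital, and formal group laws are commutative and one-dimensional. The integer $n\geq3$ is fixed throughout. We refer to \cite{bp15} for complex bordism and genera, to \cite{hbj92} for elliptic genera of level~$N$, and to \cite{km85} for elliptic curves over rings.

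\section{Preliminaries}

By Quillen's theorem \cite{q69}, genera $MU_*\to R$ correspond bijectively to formal group laws $F$ over~$R$. We write $x+_Fy$ and $x-_Fy$ for the sum and the difference, and $\bar x$ for the inverse of~$x$.

\begin{definition}
Let $T_*(Z)\subseteq MU_*(Z)$ be the subgroup of the classes of composites $\IP(\xi)\to B\to Z$. Here $B$ is a closed stably complex manifold, $\xi$ is a complex vector bundle of rank $n$ over~$B$, and the bundle of lines $\IP(\xi)$ has its induced stably complex structure. We put $I_n:=T_*(\mathrm{pt})$, and call a formal group law a {\em solution} if its genus annihilates~$I_n$.
\end{definition}

Let $\pi$ be the projection of the universal projective bundle over~$BU(n)$. By Quillen's formula for the Gysin map (\cite{q69}, cf.~\cite[Chapter~9]{bp15}), the restriction of $\pi_!(1)$ to the classifying space $BT^n$ of the maximal torus is
\begin{equation}\label{S}
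S_n=\sum_{i=1}^n\prod_{j\neq i}\frac1{x_j-_Fx_i}\;\in\;MU_*[[x_1,\dots,x_n]].
\end{equation}

\begin{lem}\label{ideal}
The coefficients of $S_n$ generate $I_n$, and $T_*(Z)=I_n\cdot MU_*(Z)$.
\end{lem}
\bpf
Let $J$ be the ideal generated by these coefficients. By the theorem on symmetric functions, $J$ is also generated by the coefficients of $\pi_!(1)$ as a series in the Chern classes. The class of $\IP(\xi)\to B\to Z$ is the image of $\pi_!(1)\cap[B]$, so $T_*(Z)\subseteq J\cdot MU_*(Z)$. Conversely, each coefficient of $S_n$ is the pairing of $S_n$ with an element of $MU_*(BT^n)$. If $B\to BT^n$ represents this element, the pairing is the class of the induced projective bundle over~$B$. Thus $J=I_n$. Taking products of manifolds gives $I_n\cdot MU_*(Z)\subseteq T_*(Z)$.
\epf

Hence $F$ is a solution if and only if the sum in (\ref{S}) vanishes for~$F$. This is Hirzebruch's functional equation with right-hand side zero. The denominators are harmless over any ring, since $x_j-_Fx_i$ is a unit multiple of the non-zero-divisor $x_j-x_i$.

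Next we recall the elliptic genera. For $N\geq2$, an {\em $N$-triple} $(E,Q,\omega)$ over a $\IZ[1/N]$-algebra $R$ consists of an elliptic curve $E/R$ with origin~$O$, a section $Q$ disjoint from $O$ with $NQ=O$, and a nowhere vanishing invariant differential~$\omega$. Let $z$ be a formal parameter at $O$ with $dz=\omega$ at~$O$. There is a unique function $f=z^{-N}+\cdots$ with divisor $N(Q)-N(O)$. It has a unique $N$-th root $g=z^{-1}+\cdots$ in~$R((z))$. The {\em law of the triple} is the formal group law of $E$ in the coordinate $x=1/g$. It does not change if $N$ is replaced by a multiple that is invertible in~$R$.

The triples in which $Q$ has exact order $N$ are classified by a smooth $\IZ[1/N]$-algebra $\Ell_N$, the graded ring of weakly holomorphic modular forms for $\Gamma_1(N)$ (see~\cite{km85}). In particular, $\Ell_N$ is reduced and torsion-free, so its elements are detected by its complex points.

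\begin{definition}
The {\em elliptic genus of level $N$} is the genus $\varphi_N:MU_*\to\Ell_N$ of the law of the universal triple. {\em Elliptic homology of level $N$} is the functor $(\Ell_N)_*(Z):=MU_*(Z)\otimes_{MU_*}\Ell_N$.
\end{definition}
This functor is a homology theory by~\cite{f92}.

To define $\Delta$, take any law $F$ over $R$. For $h\in R((x))$ put $h^*(x):=h(\bar x)$. Let $D$ be the invariant derivation with $Dx=1+O(x)$, and set
\begin{equation}\label{XY}
g:=x^{-1},\qquad X:=-gg^*=x^{-2}+\cdots,\qquad Y:=g^*\,Dg=x^{-3}+\cdots.
\end{equation}
There are unique $a_1,a_2,a_3,a_4,a_6\in R$ such that the coefficients of $x^{-5}$, $x^{-4}$, $x^{-3}$, $x^{-2}$ and $x^0$ vanish in
\[
Y^2+a_1XY+a_3Y-X^3-a_2X^2-a_4X-a_6.
\]
For the universal law, $a_i\in MU_{2i}$. We let $\Delta\in MU_{24}$ be the discriminant of the Weierstrass equation with these coefficients.

\begin{lem}\label{elliptic}
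{\em(a)} For the law of an $N$-triple over a local ring~$R$, the series $X$, $Y$ generate the coordinate ring of $E\setminus O$, and $\Delta$ is mapped to the discriminant of $(E,\omega)$. In particular, $\varphi_N(\Delta)$ is a unit.

{\em(b)} If $N\mid n$, then $\varphi_N(I_n)=0$.
\end{lem}
\bpf
(a) Let $X_1=x^{-2}+\cdots$ be the function with divisor $(Q)+(-Q)-2(O)$. Comparing divisors and leading terms gives $X^N=(-1)^Nff^*=X_1^N$. Since $N$ is invertible, $X=X_1$. Furthermore, $Y=-X\,Df/(Nf)$. Away from $O$, the function $Df/(Nf)$ has only a simple pole along~$Q$, where $X$ vanishes. So $X$ and $Y$ are regular on $E\setminus O$, and by (\ref{XY}) they are Weierstrass coordinates. The coefficients of their equation must be the~$a_i$, and its invariant differential is~$\pm\omega$.

(b) We recall the argument from~\cite{hbj92}. It suffices to consider a complex curve $E=\IC/\Lambda$ with $\omega=dz$. Then $g$ is meromorphic on~$\IC$, and translations by $\Lambda$ multiply it by $N$-th roots of~1. Hence $z\mapsto\prod_{j=1}^ng(z_j-z)$ is an elliptic function. The sum of its residues is $-\sum_i\prod_{j\neq i}g(z_j-z_i)$, and it vanishes.
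\epf

We also need the laws that appear at the cusps. The two-parameter Todd law over $\IZ[u,v]$ is
\[
F_{u,v}(x,y)=\frac{x+y-(u+v)xy}{1-uvxy}.
\]
Over a field with $u\neq v$, it is the law of $\Gm$ (with standard coordinate~$t$) for $1/x=(ut-v)/(t-1)$. For $u=v$, it is the law of $\Ga$ (with standard coordinate~$s$) for $1/x=1/s+u$. For coprime integers $0<j<N$, let $F_{\lambda,j/N}$ be the law of $\Gm$ over $\IZ[1/N][\lambda^{\pm1}]$ for $1/x=\lambda\,t^{j/N}/(t-1)$, where $t^{j/N}$ is the binomial series in $t-1$. We write $\Phi_N(u,v)$ for the homogeneous cyclotomic polynomial.

\begin{lem}\label{cusps}
{\em(a)} For the law $F_{u,v}$ we have $S_n=\prod_{N\mid n,\,N>1}\Phi_N(u,v)$.

{\em(b)} Let $N\geq2$. The genus of $F_{u,v}$ over $\IZ[u,v]/(\Phi_N)$ and the genus of $F_{\lambda,j/N}$ both annihilate $\Delta$ and $\ker\varphi_N$.
\end{lem}
\bpf
(a) We may take $u\neq v$ in~$\IC$. The form $\prod_{j=1}^n\frac{ut_j-vt}{t_j-t}\,\frac{dt}t$ has residues $u^n$ at $0$ and $-v^n$ at~$\infty$. Its other residues add up to $-(u-v)S_n$. Hence $S_n=(u^n-v^n)/(u-v)$.

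(b) It suffices to treat the complex points $v=\zeta u\neq0$, with $\zeta$ a primitive $N$-th root of~1, and $\lambda\in\IC^\times$. For $0<q<1$ put
\[
\theta(t)=(1-t)\prod_{m\geq1}(1-q^mt)(1-q^m/t),\qquad\text{so that}\quad\theta(qt)=-t^{-1}\theta(t).
\]
The functions
\[
u\zeta\,\frac{\theta(t/\zeta)}{\theta(t)}\qquad\text{and}\qquad-\lambda\,t^{j/N}\,\frac{\theta(q^{j/N}t)}{\theta(t)}
\]
have $N$-th powers invariant under $t\mapsto qt$. They are thus the functions $g$ of triples on $\IC^\times/q^{\IZ}$, with the points $Q=\zeta$ and $Q=q^{-j/N}$ of exact order~$N$. As $q\to0$ they converge near $t=1$ to $(ut-v)/(t-1)$ and $\lambda t^{j/N}/(t-1)$. So our two laws are coefficientwise limits of complex specialisations of~$\varphi_N$. The differentials $\omega$ converge to non-zero multiples of $dt/t$, and therefore the discriminants tend to~0.
\epf

\section{Solutions over a field}

We start with a construction that works over any ring~$R$. Given a law~$F$, define the translation homomorphism
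\[
\tau:R((x))\longrightarrow R((x))[[y]],\qquad \tau h=h(x+_Fy)=\sum_{m\geq0}(D_mh)\,y^m.
\]
The operators $D_m$ preserve $R[[x]]$, and $D_1=D$. By associativity of~$F$, each $D_lD_m$ is an $R$-linear combination of the~$D_k$. Put
\[
V:=\sum_{m\geq0}R\,D_mg,\qquad W:=V^*,\qquad A:=\{h\in R((x))\mid hV\subseteq V\}.
\]
Since $D_mg=(-1)^mx^{-m-1}+\cdots$, we have
\begin{equation}\label{split}
R((x))=V\oplus R[[x]].
\end{equation}
Call a submodule of $R((x))$ {\em stable} if all $D_m$ preserve it. Then $V$ is stable. The identity $\tau(g^*)=\sum_m(D_mg)^*\,\bar y^m$ shows that $W$ is spanned by the $D_m(g^*)$, so $W$ is stable too. A product of submodules means the span of the products of their elements. Products of stable submodules are stable because $\tau$ is multiplicative.

\begin{prop}\label{key}
The algebra $A$ is stable. If $F$ is a solution, then
\[
W^{n-1}\subseteq V,\qquad V^{n-1}\subseteq W,\qquad V^e\subseteq A,\qquad\text{where } e:=n(n-2).
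\]
\end{prop}
\bpf
Extend $\tau$ to a continuous $R[[y]]$-linear endomorphism of $R((x))[[y]]$. It is the identity modulo~$y$, so it maps $V[[y]]$ onto itself. For $h\in A$ we get $\tau(h)V[[y]]=\tau(hV[[y]])\subseteq V[[y]]$. Thus all $D_mh$ lie in~$A$.

Now put $x_1=x$ and $x_j=y_j$ for $j\geq2$ in the equation $S_n=0$. With $\delta:=\prod_{2\leq i<j}(y_i-y_j)$, we obtain the following identity in $R((x))[[y_2,\dots,y_n]]$:
\[
\delta\prod_{j=2}^ng^*(x-_Fy_j)=-\sum_{i=2}^ng(x-_Fy_i)\cdot\frac{\delta}{\prod_{j\geq2,\,j\neq i}(y_j-_Fy_i)}.
\]
The fractions on the right lie in $R[[y_2,\dots,y_n]]$, so the right-hand side has coefficients in~$V$. Multiplication by $\delta$ is injective on $(R((x))/V)[[y_2,\dots,y_n]]$. Hence the product $\prod_jg^*(x-_Fy_j)$ has coefficients in~$V$. Expanded in the variables $\bar y_j$, its coefficients are all the products $D_{m_2}(g^*)\cdots D_{m_n}(g^*)$. This proves the first inclusion, and applying $*$ gives the second. Finally, $V^eV=(V^{n-1})^{n-1}\subseteq W^{n-1}\subseteq V$.
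\epf

The next lemma recognises the group law of an elliptic curve.

\begin{lem}\label{law}
Let $E$ be an elliptic curve over a local ring~$R$, let $x$ be a formal parameter at~$O$, and let $F$ be any law over~$R$. If the coordinate ring $B\subseteq R((x))$ of $E\setminus O$ is stable for~$F$, then $F$ is the formal group law of $E$ in the coordinate~$x$.
\end{lem}
\bpf
Choose a Weierstrass coordinate $Y_0\in B$ with a triple pole. The two standard affine charts of $E$ have the rings $B$ and $B[Y_0^{-1}]\cap R[[x]]$, and their intersection has the ring $B[Y_0^{-1}]$. All three are stable. So, for each~$m$, the map $\tau$ defines an automorphism of $E$ over $R[y]/(y^m)$. It is the identity modulo $y$ and sends $O$ to the point $x=y$. Compose it with the translation by the negative of this point. The result fixes $O$ and is the identity modulo a nilpotent ideal, so it is the identity by rigidity \cite[Sections~2.4--2.5]{km85}. Thus $\tau$ is the translation by~$y$ on~$E$.
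\epf

\begin{theorem}\label{field}
Let $k$ be an algebraically closed field of any characteristic. A law $F$ over $k$ is a solution if and only if, for some divisor $N>1$ of~$n$, it is one of the following:
\begin{enumerate}
\item[{\em(i)}] the law of an $N$-triple, with $N$ invertible in $k$ and $Q$ of exact order~$N$;
\item[{\em(ii)}] $F_{u,v}$, with $\Phi_N(u,v)=0$;
\item[{\em(iii)}] $F_{\lambda,j/N}$, with $N$ invertible in $k$ and $\lambda\in k^\times$.
\end{enumerate}
The image of $\Delta$ in $k$ is non-zero in case {\em(i)} and zero in the other two cases.
\end{theorem}
\bpf
The ``if'' part and the last sentence follow from Lemmas \ref{elliptic} and~\ref{cusps}. Assume that $F$ is a solution. We first construct a curve, then a group, and then we compute~$g$.

{\em The curve.} If $h\in A\cap xk[[x]]$, then $hg\in V\cap k[[x]]=0$. So every non-constant element of $A$ has a pole. By Proposition~\ref{key}, $A$ contains the elements $g^{e-1}D_mg$, so all pole orders $\geq e$ occur. Hence the fraction field $K\subseteq k((x))$ of $A$ contains an element of order one.

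Put $f:=g^e\in A$. In each residue class modulo~$e$, choose an element of $A$ of least pole order. By induction on the pole order, these $e$ elements generate $A$ as a $k[f]$-module. Thus $[K:k(f)]\leq e$, and $K$ is the function field of a smooth projective curve~$C$. The $x$-adic valuation is a point $O\in C$ with formal parameter~$x$. Since $f$ has a pole of order $e$ at~$O$, it has no other pole. Therefore the integral closure $\tilde A$ of $A$ is the coordinate ring of $C\setminus O$. Note also that $v/g=vg^{e-1}/g^e\in K$ for $v\in V$, that is,
\begin{equation}\label{rank}
V\subseteq Kg,\qquad W\subseteq K^*g^*,
\end{equation}
where $K^*$ is the image of $K$ under~$*$.

{\em The group.} As $A$ is stable, so is~$K$. For $h\in\tilde A$, the element $\tau h$ lies in the fraction field of $\tilde A[[y]]$ and is integral over this ring. The ring is regular, hence integrally closed, so $\tilde A$ is stable. (This is Seidenberg's argument~\cite{s66}.) The local ring $K\cap k[[x]]$ at $O$ is stable as well. Consequently $\tau$ defines a compatible system $\phi(y)$ of automorphisms of $C$ over the rings $k[y]/(y^m)$. It satisfies $\phi(y)\phi(y')=\phi(y+_Fy')$ and sends $O$ to the point $x=y$. In particular, $D$ is a non-zero regular vector field on~$C$, so the genus of $C$ is at most one.

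If the genus is one, put $G:=(C,O)$. By Lemma~\ref{law}, $F$ is the law of~$G$.

If the genus is zero, then $\phi\in PGL_2(k[[y]])$. Let $H$ be the closed subvariety defined by the kernel of $k[PGL_2]\to k[[y]]$. The map $k[[y]]\otimes k[[y']]\to k[[y,y']]$ is injective, so $H$ is a commutative subgroup. It is connected and non-trivial, and hence conjugate to the standard $\Gm$ or~$\Ga$. Since $H$ moves~$O$, the orbit map identifies $H$ with an open subset $G\subseteq C$, with $O$ as the neutral element. Again $F$ is the law of~$G$.

In either case $\tau$ is the translation on~$G$ and $*$ is induced by the inversion of $G$. In particular, $K^*=K$.

{\em The zeros of $f$.} The function $f$ has $e$ zeros on $C$, counted with multiplicity. We claim that $e$ divides $\ord_Qf$ for each $Q\in G\setminus O$. For a non-zero $h\in\tilde A$, the values $(D_mh)(Q)$ are the Taylor coefficients of $h$ at~$Q$, so they are not all zero. As $V^e\subseteq\tilde A$ is stable and non-zero, some product $v_1\cdots v_e$ with $v_i\in V$ does not vanish at~$Q$. Its $e$-th power is the product of the functions $v_i^e\in\tilde A$. Hence
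\[
0=\ord_Q(v_1^e)=e\,\ord_Q(v_1/g)+\ord_Qf,
\]
as claimed.

Below we use repeatedly that an element of $k((x))$ with a constant power is constant. We also use that, by (\ref{rank}) and Proposition~\ref{key}, $g^{n-1}\in Kg^*$. Thus
\begin{equation}\label{power}
gg^*\in K\quad\Longrightarrow\quad g^n\in K.
\end{equation}

{\em Case $G$ elliptic:} By the claim, $f$ has divisor $e(Q)-e(O)$ for some $Q\neq O$. Then $(gg^*)^e=ff^*$ is the $e$-th power of a function with divisor $(Q)+(-Q)-2(O)$. So $gg^*\in K$, and by (\ref{power}) $g^n$ is a function with divisor $n(Q)-n(O)$. The order $N$ of $Q$ therefore divides~$n$, and $g^N$ is a function with divisor $N(Q)-N(O)$. Suppose that $p=\operatorname{char}k$ divides~$N$. Then $D(g^N)=0$, and the kernel of $D$ on $K$ consists of the $p$-th powers. So $g^{N/p}\in K$, which contradicts the definition of~$N$. Taking $\omega=dx$ at~$O$, we are in case~(i).

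{\em Case $G=\Gm$:} By the claim, $f$ is a constant multiple either of $(t-b)^e/(t-1)^e$ with $b\neq0,1$, or of $t^l/(t-1)^e$ with $0\leq l\leq e$. In the first case, and also when $l\in\{0,e\}$, we have $g=(ut-v)/(t-1)$ with $u\neq v$. Then $F=F_{u,v}$, and Lemma~\ref{cusps}(a) gives~(ii).

Otherwise write $l/e=j/N$ in lowest terms, with $0<j<N$. Then $((t-1)g)^N$ is a constant multiple of~$t^j$. If the characteristic divided~$N$, it would not divide~$j$, and differentiation would give a contradiction. So $g=\lambda t^{j/N}/(t-1)$. Now $gg^*$ is a constant multiple of $t/(t-1)^2$. Hence $g^n\in K$ by~(\ref{power}), which forces $N\mid n$. This is case~(iii).

{\em Case $G=\Ga$:} Here $f$ is a constant multiple of $(s-b)^e/s^e$ with $b\neq0$, or of~$s^{-e}$. After rescaling $s$ we have $g=1/s+u$. Then $F=F_{u,u}$, and Lemma~\ref{cusps}(a) gives~(ii).
\epf

\begin{corollary}\label{radical}
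In the integral bordism ring $MU_*$,
\[
\sqrt{I_n}=\bigcap_{N\mid n,\;N>1}\ker\varphi_N.
\]
Equivalently, a closed stably complex manifold has a power bordant to a projectivised vector bundle of rank $n$ if and only if its elliptic genera of all levels $N>1$ dividing $n$ vanish.
\end{corollary}
\bpf
The right-hand side contains $I_n$ by Lemma~\ref{elliptic}(b). It is a radical ideal because the rings $\Ell_N$ are reduced. Conversely, a prime ideal containing $I_n$ is the kernel of the genus of a solution over an algebraically closed field. By Theorem~\ref{field} and Lemma~\ref{cusps}(b), it contains $\ker\varphi_N$ for some divisor $N>1$ of~$n$.
\epf

\begin{remark}\em
The radical cannot be omitted. Rationally, all $\varphi_N$ factor through the Krichever--H\"ohn genus, whose image is a polynomial ring on generators of degrees $2,4,6,8$ \cite{h91,t00}. This ring has rank 6 in degree~10, whereas $MU_{10}$ has rank~7. So the common kernel is non-zero in degree~10. On the other hand, $I_n$ vanishes in degrees below $2n-2$. Hence $I_n$ is not a radical ideal for $n\geq7$.\hfill$\Diamond$
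\end{remark}

Theorem~\ref{field} also bounds the height of a solution.

\begin{corollary}
A formal group law of finite height at least 3, over a field of positive characteristic, is not a solution in any coordinate.
\end{corollary}

\section{Elliptic homology from projective bundles}

We now show that the nilpotents found in the preceding remark disappear once $n$ and $\Delta$ are inverted.

\begin{theorem}\label{main}
The elliptic genera induce an isomorphism of graded rings
\[
(MU_*/I_n)\big[\tfrac1n,\Delta^{-1}\big]\;\cong\prod_{N\mid n,\;N>1}\Ell_N\big[\tfrac1n\big].
\]
\end{theorem}
\bpf
Call the two sides $L$ and~$M$. Lemma~\ref{elliptic} gives a homomorphism $L\to M$. Let $R$ be a local $\IZ[1/n]$-algebra. The $R$-points of $L$ are the solutions over $R$ for which $\Delta$ is a unit. Since $E[n]$ is \'etale, the $R$-points of $M$ are the isomorphism classes of $n$-triples. The main task is to show that these two sets correspond bijectively.

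{\em Step 1: a triple is determined by its law.} Suppose that two $n$-triples have the same law. By Lemma~\ref{elliptic}(a), both curves have the affine coordinate ring $R[X,Y]\subseteq R((x))$. This identifies the curves, and also the differentials, which equal $dx$ at~$O$. The two sections are then both the zero locus of~$g^n$, as sets. So they agree at the closed point, and hence they agree, because $E[n]$ is \'etale.

For Steps 2--4, let $F$ be a solution over $R$ with $\Delta$ a unit. Let $k$ be an algebraic closure of the residue field. Denote by $V_k$ and $A_k$ the objects attached to the image of $F$ over~$k$. The space $V_k$ is spanned by the image of~$V$, and the decomposition (\ref{split}) commutes with passing to~$k$. By Theorem~\ref{field} and its proof, there are an elliptic curve $E_k$ and a point $Q_k\neq O$ such that $A_k$ consists of functions regular on $E_k\setminus O$, and $g^e$ has divisor $e(Q_k)-e(O)$.

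{\em Step 2: $A$ is the coordinate ring of an elliptic curve.} We first show that
\begin{equation}\label{gap}
A\cap x^{-1}R[[x]]=R.
\end{equation}
Take an element $h$ of the left-hand side. After subtracting a constant, $h=cx^{-1}+O(x)$. Let $v_2$ be the element of $V$ with polar part~$x^{-2}$. Since $hg\in V$, we get $hg=cv_2$ from~(\ref{split}), that is, $h=c\,xv_2$. The image of $xv_2$ over $k$ has a simple pole, so it does not belong to~$A_k$. Hence, for some~$m$, the $R[[x]]$-component of $xv_2\,D_mg$ in (\ref{split}) has a coefficient that is a unit. But $c$ annihilates this component, as $h\,D_mg\in V$. Therefore $c=0$ and $h=0$.

Next we produce elements of~$A$. Let $U:=V\cap x^{-3}R[[x]]$, a free module of rank~3, and let $U_k$ be its analogue over~$k$. For $v\in U_k$, the function $v^e=(v/g)^eg^e$ is regular away from~$O$. Hence $v/g\in H^0\big(E_k,(Q_k)+2(O)\big)$. This space has dimension~3, so it equals $U_k/g$. A plane cubic is projectively normal, and therefore
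\[
U_k^e=g^e\,H^0\big(E_k,\,e(Q_k)+2e(O)\big)=H^0\big(E_k,\,3e(O)\big).
\]
Consider the map $U^e\to R^{3e}$ that records the coefficients of $x^0$ and $x^{-2},x^{-3},\dots,x^{-3e}$. By the last formula it becomes surjective over~$k$, so it is surjective by Nakayama's lemma. Thus $U^e\subseteq V^e\subseteq A$ contains elements
\[
X_0=x^{-2}+\cdots,\qquad Y_0=x^{-3}+\cdots.
\]
It also contains an element with constant term 1 and at most a simple pole, which equals 1 by~(\ref{gap}). As $V^e$ is an ideal of~$A$, it follows that
\begin{equation}\label{inv}
V^e=A.
\end{equation}

The monomials $X_0^i$ and $X_0^iY_0$, $i\geq0$, have leading coefficient 1 and pole orders $0,2,3,4,\dots$. By (\ref{gap}) they form a basis of~$A$. In particular, $X_0$ and $Y_0$ satisfy a Weierstrass equation, and $A$ is its affine coordinate ring. Over $k$ this is an equation of~$E_k$, so it defines an elliptic curve $E$ over~$R$. The standard parameter $X_0/Y_0$ at $O$ equals $x+\cdots$, so $x$ is a formal parameter too. By Proposition~\ref{key} and Lemma~\ref{law}, $F$ is the law of $E$ in the coordinate~$x$. In particular, $*$ preserves $A$ and is induced by the inversion of~$E$.

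{\em Step 3: the section $Q$.} The module $Ag$ has a basis with leading coefficients 1 and pole orders $1,3,4,\dots$. Hence $V=Ag\oplus Rv_2$. The algebra $A$ acts on $V/Ag\cong R$ through a homomorphism $A\to R$. This is a section $Q$ of $E$ disjoint from~$O$. Its ideal is $\mathfrak q=\{h\in A\mid hV\subseteq Ag\}$. By (\ref{inv}) we have $\mathfrak q=gV^{e-1}$, and so
\begin{equation}\label{q}
\mathfrak qV=Ag,\qquad\mathfrak q^*W=Ag^*.
\end{equation}

{\em Step 4: $V^n=A$.} Proposition~\ref{key} and (\ref{inv}) give
\[
W\subseteq WV^e=W\,(V^{n-1})^{n-2}\,V^{n-2}\subseteq W^{n-1}V^{n-2}\subseteq V^{n-1}\subseteq W.
\]
Thus $V^n=VW$. The function $X_1:=X_0-X_0(Q)$ has divisor $(Q)+(-Q)-2(O)$. So $\mathfrak{q}\mathfrak{q}^*=AX_1$, and $X_1^*=X_1$. Multiplying the two equations in~(\ref{q}), we find
\[
VW=A\chi,\qquad\text{where}\quad\chi:=-gg^*/X_1\in1+xR[[x]],\quad\chi^*=\chi.
\]
Since $VW$ is stable, the coefficients of $\tau(\chi)/\chi$ lie in $A\cap R[[x]]=R$. Setting $x=0$ shows that $\chi(x+_Fy)=\chi(x)\chi(y)$. Hence $\chi^2=\chi\chi^*=1$. Moreover, $A\chi^{n-2}=V^e=A$, so $\chi^{n-2}\in A\cap R[[x]]=R$, and this constant is~1. Therefore $\chi^n=1$. As $n$ is invertible and $\chi(0)=1$, we conclude that $\chi=1$ and $V^n=A$.

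Now (\ref{q}) gives $\mathfrak q^n=Ag^n$. In other words, $g^n$ is a function on $E$ with divisor $n(Q)-n(O)$. By Abel's theorem, $nQ=O$. If $\omega$ is the invariant differential equal to $dx$ at~$O$, then $F$ is the law of the $n$-triple $(E,Q,\omega)$. Together with Step~1, this shows that $L\to M$ induces a bijection on points with values in any local ring.

{\em Step 5: conclusion.} Let $\mathfrak p$ be a prime ideal of~$L$. Put $M':=M\otimes_LL_{\mathfrak p}$, and let $i:L_{\mathfrak p}\to M'$ be the natural map. The point $L\to L_{\mathfrak p}$ lifts to~$M$, which gives $r:M'\to L_{\mathfrak p}$ with $ri=\mathrm{id}$. The endomorphisms $ir$ and $\mathrm{id}$ of $M'$ agree on~$L_{\mathfrak p}$. By uniqueness of lifts, they agree after composition with the map from $M'$ to any of its local rings. So $ir=\mathrm{id}$. Thus $L\to M$ is an isomorphism at every prime ideal of~$L$, and hence an isomorphism.
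\epf

By Lemma~\ref{ideal}, $MU_*(Z)/T_*(Z)=MU_*(Z)\otimes_{MU_*}MU_*/I_n$. Theorem~\ref{main} therefore yields the description of elliptic homology announced in the introduction.

\begin{corollary}\label{homology}
For every $n\geq3$ there is an isomorphism, natural in the space~$Z$,
\[
\big(MU_*(Z)/T_*(Z)\big)\big[\tfrac1n,\Delta^{-1}\big]\;\cong\bigoplus_{N\mid n,\;N>1}(\Ell_N)_*(Z)\big[\tfrac1n\big].
\]
In particular, the left-hand side is a homology theory.
\end{corollary}

Finally, let $n$ be a power of a prime~$p$. Then case (i) of Theorem~\ref{field} does not occur in characteristic~$p$. So no maximal ideal of $(MU_*/I_n)[\Delta^{-1}]$ contains~$p$, and $p$ is already a unit in this ring. We arrive at:

\begin{corollary}
If $n\geq3$ is a prime power, then Theorem~\ref{main} and Corollary~\ref{homology} hold without inverting~$n$. In particular, for every odd prime~$p$, complex bordism modulo $\IC\IP^{p-1}$-bundles, with $\Delta$ inverted, is elliptic homology of level~$p$.
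\end{corollary}

\end{document}
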